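\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\SW}{\mathrm{SW}}

\newcounter{item}[section]
\renewcommand{\theitem}{\thesection.\arabic{item}}
\newenvironment{Stmt}[1]{\refstepcounter{item}\par\vspace{0.4cm}\noindent
{\bf(\theitem)}\ {\sc #1:}\ \it}{\par\vspace{0.4cm}}
\newenvironment{Pf}[1][Proof]{\par\noindent{\sc #1:}\ }
{\quad$\blacksquare$\par\vspace{0.4cm}}

\title{Moduli spaces of symplectic forms and knotted holomorphic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct simply connected four-manifolds with arbitrarily many
inequivalent symplectic forms which cannot be told apart by first Chern classes
and Seiberg--Witten invariants. The set of divisibilities of the Chern classes
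of all symplectic forms on the manifold can be prescribed at the same time,
subject only to parity. We also find a simply connected four-manifold with
$b_+=1$ whose moduli space of symplectic forms is disconnected.
\end{abstract}

\section{Introduction}

This paper concerns the components of the moduli space $\M(X)$ of symplectic
forms modulo diffeomorphism on a closed four-manifold $X$, and the means by
which they can be told apart. We compare two relations on forms.

\begin{Stmt}{Definition}
Symplectic forms $\omega,\omega'$ on $X$ are \emph{equivalent} if, for some
diffeomorphism $f$, a path of symplectic forms joins $\omega$ to $f^*\omega'$.
Suppose $X$ is simply connected, is oriented by both forms, and has $b_+>1$. The
forms are \emph{SW-indistinguishable} if some orientation-preserving
homeomorphism $h$ satisfies $h^*c_1(\omega')=c_1(\omega)$ and
$\SW_X\circ h^*=\pm\SW_X$, where $\SW_X\colon H^2(X;\Z)\to\Z$ is the
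Seiberg--Witten invariant.
\end{Stmt}

\noindent The equivalence classes are the components of $\M(X)$, and equivalent
forms are SW-indistinguishable. The first inequivalent forms in dimension four
were found by McMullen and Taubes \cite{MT}. Smith \cite{Sm} gave, for each $n$,
a simply connected manifold with $n$ forms whose Chern classes have different
divisibilities. Vidussi \cite{Vi} obtained $n$ inequivalent forms on a homotopy
$K3$ surface, and Hamilton \cite{Ha} extended Smith's construction in his study
of divisible canonical classes. In these papers, and in all simply connected
examples known to us, inequivalence is read off from the Chern classes and the
Seiberg--Witten invariant. Our main result determines which sets of positive
divisibilities occur, and shows that there can be many components which these
data do not separate.

\begin{Stmt}{Theorem}\label{main}
Let $D$ be a non-empty finite set of positive integers, all of the same parity,
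and let $n\geq1$. There is a closed simply connected four-manifold $X$ such that
\begin{enumerate}
\item the set of divisibilities of $c_1(\omega)$, as $\omega$ ranges over all
symplectic forms on $X$, is exactly $D$;
\item for each $d\in D$ there are $n$ symplectic forms on $X$, with Chern
classes of divisibility $d$, which are pairwise inequivalent and pairwise
SW-indistinguishable.
\end{enumerate}
For $n=1$ one can take $X$ homeomorphic to $K3$ if the elements of $D$ are even,
and to $3\C\pp^2\sharp19\overline{\C\pp}{}^2$ if they are odd.
\end{Stmt}

\noindent The hypotheses on $D$ are necessary: every $c_1(\omega)$ reduces to
$w_2(X)$, and the Chern classes fall into finitely many orbits under
diffeomorphisms \cite{LL}. The value $b_+=3$ in the last sentence is the least
possible, since Li and Liu \cite{LL} show that on an oriented manifold with
$b_+=1$ the Chern class is unique up to sign and diffeomorphism. Even in that
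case the moduli space need not be connected.

\begin{Stmt}{Theorem}\label{bplusone}
There is a symplectic manifold $(X,\omega)$, homeomorphic to
$\C\pp^2\sharp9\overline{\C\pp}{}^2$, on which $\omega$ and $-\omega$ are
inequivalent.
\end{Stmt}

\noindent We comment on two related questions before describing the method.

\vspace{0.2cm}
\noindent$\bullet$ \textbf{Reversing the form:} Gauge theory is symmetric under
conjugation, so the Seiberg--Witten invariant never separates $\omega$ from
$-\omega$. Rigid surfaces without anti-holomorphic automorphisms, such as fake
projective planes, give examples where the two are inequivalent \cite{KK}; see
also \cite{LN}. Those examples depend on a large fundamental group. We know of
no earlier simply connected example, and of no earlier simply connected manifold
with $b_+=1$ and disconnected moduli space.

\vspace{0.2cm}
\noindent$\bullet$ \textbf{Equal Chern classes:} Both \cite{Sm} and \cite{Vi}
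ask whether inequivalent forms can have the same Chern class, as they must if
$\pi_0\M(X)$ is ever infinite. The non-isotopic forms of Lin, Wu, Xie and Zhang
\cite{LWXZ} are related by diffeomorphisms, and the canonical forms on the
Horikawa pairs with $K^2=16m$ have turned out to be symplectomorphic \cite{AAK}.
Taken literally, the question has an elementary answer, which we have not seen
recorded.

\begin{Stmt}{Proposition}\label{sol}
There is a torus bundle over the torus with a symplectic form $\omega$ such that
$c_1(\omega)=c_1(-\omega)=0$ and $\omega$ is not equivalent to $-\omega$.
\end{Stmt}

\noindent We do not settle the question for simply connected manifolds, nor do
we decide whether $\pi_0\M(X)$ can be infinite. The Chern classes in the second
part of (\ref{main}) are distinct, and we do not know whether diffeomorphisms
relate them. Our method does give the following alternative, in which the
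undecided point is purely one of smooth topology.

\begin{Stmt}{Proposition}\label{infinite}
There are infinitely many symplectic manifolds homeomorphic to $K3$, with the
same Seiberg--Witten invariant, no two of which are related by diffeomorphism
and deformation. Hence either one of them has infinite $\pi_0\M$, or they
represent infinitely many diffeomorphism types.
\end{Stmt}

\noindent The new invariant behind (\ref{main}), (\ref{bplusone}) and
(\ref{infinite}) is the knot type of a holomorphic torus. By a $J$-holomorphic
\emph{cycle} we mean a finite sum of closed irreducible $J$-holomorphic curves
with positive multiplicities.

\begin{Stmt}{Definition}
An embedded oriented torus $C\subset(X,\omega)$ of square zero is
\emph{isolated} if $[C]$ is primitive and there is an $\omega$-tame $J$ for
which $C$ is holomorphic, is Fredholm regular, and is the only connected
$J$-holomorphic cycle in its homology class.
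\end{Stmt}

\begin{Stmt}{Theorem}\label{persist}
Let $C\subset(X,\omega)$ and $C'\subset(X',\omega')$ be isolated tori. Suppose
$f\colon X\to X'$ is a diffeomorphism such that $f_*[C]=[C']$ and $f^*\omega'$
is joined to $\omega$ by a path of symplectic forms. Then $f$ is isotopic to a
diffeomorphism carrying $C$ to $C'$ as oriented tori.
\end{Stmt}

\noindent We shall build isolated tori whose complements have the fundamental
group of a Dehn surgery on a non-invertible knot. No orientation-preserving
diffeomorphism reverses such a torus, whereas changing the sign of the form on
one summand of a fibre sum does.

The change of sign is the device of \cite{MT,Sm}. The four-manifolds of the next
section are those of \cite{FS,MT}, and the use of spliced two-component links to
obtain polygons with many vertices comes from \cite{Vi}. The proof of
(\ref{persist}) is the cobordism argument underlying the Gromov invariant
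\cite{TaGr}, keeping track of isotopy classes. Isotopy invariants of surfaces
are applied to spaces of symplectic forms in \cite{LWXZ}, and fundamental groups
of complements are used to separate homologous symplectic surfaces in
\cite{Sm2}.

\section{Fibre sums over three-manifolds}

We identify $H^2$ with $H_2$ by Poincar\'e duality and write
$K(\omega)=-c_1(\omega)$. We use Gompf's symplectic sum \cite{Go} only along
tori of square zero. After one of the forms is rescaled, the sum can be formed
using any orientation-preserving identification of the tori and any normal
framings. It leaves both forms unchanged outside arbitrarily small
neighbourhoods of the tori.

Let $E^\circ$ be the exterior of a regular fibre in the rational elliptic
surface $E(1)$. It is simply connected, it contains a sphere of square $-2$, and
every orientation-preserving diffeomorphism of $\partial E^\circ=T^3$ extends
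over it \cite[\S8.3]{GS}. Thus a compact connected oriented three-manifold $N$,
whose boundary consists of $b$ tori, determines a closed oriented manifold
$$X(N)=(S^1\times N)\cup E^\circ\cup\dots\cup E^\circ.$$
We call the $b$ copies of $E^\circ$ \emph{caps}. The group $\pi_1X(N)$ is the
quotient of $\pi_1N$ by the normal closure of the boundary subgroups. Call $N$
\emph{admissible} if $b\geq2$, $H_1(N)$ is free, and $X(N)$ is simply connected.
Then $X(N)$ has Euler characteristic $12b$ and signature $-8b$, so $b_+=2b-1$
and $b_-=10b-1$.

Define $\iota\colon H_1(N)\to H_2(X(N))$ by $\iota(\gamma)=[S^1\times\gamma]$.
Its image is isotropic. A surface in $N$ dual to $a\in H^1(N;\Z)$ can be closed
up in the caps, and gives a class $\Sigma_a$ with
$\Sigma_a\cdot\iota(\gamma)=a(\gamma)$. For admissible $N$, therefore, $\iota$
is a split injection and preserves divisibility.

Let $\Delta_N=\sum a_\gamma\gamma$, with $\gamma\in\frac12H_1(N)$, be the
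symmetrised Alexander polynomial. Let $P(N)\subset H_1(N;\R)$ be the convex hull
of the points $2\gamma$ with $a_\gamma\neq0$. The following formula is due to
Fintushel and Stern \cite{FS} for links in $S^3$. For general $N$ see \cite{MT};
it follows from \cite{MeT} and the product formula of \cite{TaT}.

\begin{Stmt}{Theorem}\label{sw}
For admissible $N$, up to one overall sign,
$\SW_{X(N)}(\iota(2\gamma))=a_\gamma$, and $\SW_{X(N)}$ vanishes on all other
classes.
\end{Stmt}

\noindent Call $a\in H^1(N;\Q)$ \emph{fibred} if it is represented by a closed
one-form $\alpha$ such that neither $\alpha$ nor $\alpha|_{\partial N}$ has a
zero. After an isotopy we may take $\alpha$ to be linear on a collar of each
boundary torus.

\begin{Stmt}{Proposition}\label{forms}
Let $N$ be admissible.
\begin{enumerate}
\item Every symplectic form $\omega$ on $X(N)$ induces the given orientation.
The function $\gamma\mapsto\omega(\iota\gamma)$ attains its maximum on $P(N)$ at
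a single vertex $v$, and $K(\omega)=\iota(v)$.
\item If $a=[\alpha]$ is fibred, then $X(N)$ has a symplectic form $\omega_a$
equal to $ds\wedge\alpha+\Omega$ on $S^1\times N$, where $s$ is the coordinate
on $S^1$ and $\Omega$ is pulled back from $N$. In particular
$\omega_a(\iota\gamma)=a(\gamma)$.
\end{enumerate}
\end{Stmt}

\begin{Pf}
With the opposite orientation, $X(N)$ has $b_+>1$ and contains a sphere of
positive square, so its Seiberg--Witten invariant vanishes \cite[\S2.4]{GS}.
Taubes \cite{Ta} shows that when $b_+>1$ the class $K(\omega)$ is basic, and
pairs with $\omega$ strictly more than any other basic class. With (\ref{sw})
this proves the first part.

The second part is the construction of \cite{MT}. Fill each boundary torus along
the slope of $\ker\alpha$. The resulting closed manifold $\widehat N$ fibres
over the circle, and $\alpha$ extends so that the cores are transverse to its
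kernel. There is a closed two-form $\Omega$ with $\alpha\wedge\Omega>0$. Then
$ds\wedge\alpha+\Omega$ is symplectic on $S^1\times\widehat N$, and the product
of $S^1$ with any transverse curve is a symplectic torus. Summing with $E(1)$
along the tori given by the cores yields $X(N)$.
\end{Pf}

\noindent Our three-manifolds will be assembled from pieces glued along tori in
the pattern of a tree. A class which is fibred on every piece is fibred, because
the linear one-forms on the collars agree. When $b_1(N)\geq2$ the polynomial
$\Delta_N$ is, up to units, the Milnor torsion of $N$. This is the product of
the torsions of the pieces, provided each gluing torus has non-zero image in
$H_1(N;\Q)$ \cite{Tu,EN}. We need two standard cases.

\begin{itemize}
\item Consider a Seifert manifold over a planar surface with $q$ boundary
circles, with regular fibre $u$. With no exceptional fibre, its torsion is
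$(u-1)^{q-2}$. With one exceptional fibre $c$, it is $(u-1)^{q-1}/(c-1)$. Every
class with $a(u)\neq0$ is fibred.
\item The exterior of a fibred knot of genus $g$, with meridian $\mu$, has
torsion $\Delta(\mu)/(\mu-1)$, where $\Delta$ has degree $2g$. Every class with
$a(\mu)\neq0$ is fibred.
\end{itemize}

\noindent The starting piece will be the exterior of one of three two-component
links. The meridians $x,y$ identify its first homology with $\Z^2$. In the
table, $P_0$ is its polygon and $\Lambda$ is the image of the homology of the
first boundary torus. The linking numbers are $1$, $2$ and $1$.

\begin{center}\small
\begin{tabular}{llll}
link & Alexander polynomial & vertices of $P_0$ & $\Lambda$\\ \hline
Hopf & $1$ & $0$ & $\Z^2$\\
$(2,4)$ torus & $1+xy$ & $\pm(1,1)$ & $\Z\oplus2\Z$\\
two-bridge $\mathfrak b(14,3)$ & $x+x^{-1}+y+y^{-1}-xy-(xy)^{-1}-1$ &
$\pm(2,0),\pm(2,2),\pm(0,2)$ & $\Z^2$
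\end{tabular}
\end{center}

\begin{Stmt}{Lemma}\label{links}
For each of these links, every non-zero rational class which is non-constant on
every edge of $P_0$ is fibred.
\end{Stmt}

\begin{Pf}
The first exterior is $T^2\times I$. The second is Seifert fibred, with regular
fibre $(2,2)$. The third has the two-bridge presentation
$$\langle x,y\mid xwx^{-1}w^{-1}\rangle,\qquad
w=yxyxy^{-1}x^{-1}y^{-1}x^{-1}y^{-1}xyxy,$$
and the polynomial in the table is $x^{-1}\partial w/\partial y$. The relator
traces a closed path in $\Z^2$ whose convex hull has vertices $(0,-1)$,
$(2,-1)$, $(3,0)$, $(3,2)$, $(1,2)$, $(0,1)$. Each of these is visited once. An
integral class which is non-zero on $x$, $y$ and $xy$ therefore attains its
maximum and its minimum exactly once along the path. By Brown's criterion
\cite[\S4]{Br} its kernel in the link group is finitely generated. The exterior
is irreducible, so the class is fibred by Stallings' theorem \cite{St}.
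\end{Pf}

\begin{Stmt}{Lemma}\label{polygon}
Let $D$ be as in (\ref{main}) and let $k\geq1$. For one of the three links there
are primitive elements $u_1,\dots,u_t$ of $\Lambda$ and positive integers
$g_1,\dots,g_t$, with $2g_t\geq k$, such that $D$ is exactly the set of
divisibilities of the vertices of
$$P=P_0+\sum_{i=1}^t[-2g_iu_i,\,2g_iu_i].$$
\end{Stmt}

\begin{Pf}
Choose the link, a modulus $\nu$ and a vector $\rho_0$ as follows.
\begin{itemize}
\item If the elements of $D$ are odd, take the torus link, $\nu=8$ and
$\rho_0=0$.
\item If they are all congruent to $\delta\in\{0,2\}$ modulo $4$, take the Hopf
link, $\nu=4$ and $\rho_0=(\delta,0)$.
\item Otherwise take the two-bridge link, $\nu=4$ and $\rho_0=(2,0)$.
\end{itemize}
In each case $\nu\Z^2\subset4\Lambda$ and $2\rho_0\in\nu\Z^2$. Call the
directions of the edges of $P_0$ \emph{special}. For the Hopf link, declare
$\pm(1,0)$ special.

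Choose a convex polygon $\Pi=-\Pi$ with an edge in each special direction and
more than $|D|$ edges between consecutive special edges. Arrange that no vertex
lies on a special line through the origin. A vertex $z$ of $\Pi$ determines a
vertex $q(z)$ of $P_0$: any linear function with a unique maximum on $\Pi$ at
$z$ is maximal on $P_0$ at $q(z)$. Put $\rho(z)=q(z)+\rho_0$ modulo $\nu$, so
that $\rho(-z)=-\rho(z)$. Label the vertices by elements $d(z)=d(-z)$ of $D$,
using every element. In the even cases we require that $4\mid d(z)$ exactly when
$\rho(z)=0$. The choice of $\rho_0$ makes this possible.

We claim that as $R\to\infty$ there are lattice points $v(z)=Rz+o(R)$, congruent
to $\rho(z)$ and of divisibility $d(z)$, such that $v(-z)=-v(z)$ and special
edges keep their directions. Up to sign, we treat at one time either both ends
of a special edge or one of the other vertices. Use an integral basis whose
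first vector is special, and parallel to the edge in the former case. In this
basis write $z=(z_1,z_2)$ and $\rho(z)=(\xi,\eta)$. Both $z_2\neq0$ and $\eta$
are the same at the two ends of a special edge.

Let $L$ be the least common multiple of $D$ and $L'$ its odd part. The following
choices give $(x_0,y_0)\equiv(\xi,\eta)$ with $\gcd(x_0,y_0)=d=d(z)$. The sign
of $y_0$ is taken to be that of $z_2$, so $y_0$ is the same at both ends.
\begin{itemize}
\item In the odd case $(\xi,\eta)=(\pm1,0)$. Take $y_0=\pm8L$ and $x_0=dx'$,
where $x'\equiv\xi d$ modulo $8$ and $x'\equiv1$ modulo $L$.
\item In the even cases with $\eta=0$, take $y_0=\pm4L$ and $x_0=d$.
\item In the even cases with $\eta=2$, take $y_0=\pm2L'$, and $x_0=d$ or $2d$
according as $\xi=2$ or $0$.
\end{itemize}
By the prime number theorem for progressions there is a prime $\ell\equiv1$
modulo $8$ with $\ell y_0=Rz_2+o(R)$. Choose $x_1\equiv x_0$ modulo $8y_0$,
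prime to $\ell$ and within a bounded distance of $Rz_1$. Then
$v(z)=(x_1,\ell y_0)$ proves the claim.

For large $R$ the $v(z)$ are the vertices of a convex polygon $P=-P$. For
adjacent $z,z'$ the vector
$$v(z')-v(z)-\bigl(q(z')-q(z)\bigr)$$
lies in $4\Lambda$ and is a positive multiple of $v(z')-v(z)$. Write these
vectors as $4g_iu_i$, taking one from each pair of opposite edges and listing a
special edge last. Then $g_t\to\infty$ with $R$. The two sides of the asserted
formula for $P$ are centrally symmetric convex polygons with the same edge
vectors, so they coincide.
\end{Pf}

\noindent To realise $P$, let $u\subset T^2$ be a linear circle. Remove a
neighbourhood of $u\times\{\frac12\}$ from $T^2\times I$, leaving the product of
a pair of pants with $u$. Glue in the exterior of a fibred knot of genus $g$,
sending its meridian to the fibre $u$ and its longitude to the meridian of the
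deleted curve. Call the result the \emph{layer} of type $(u,g)$.

A layer has the homology of $T^2\times I$. Its torsion is $\Delta(u)$, and every
class with $a(u)\neq0$ is fibred. Either boundary torus normally generates its
fundamental group, since killing $u$ kills the knot group and hence the meridian
of the deleted curve.

\vspace{0.3cm}
\begin{Pf}[Proof of (\ref{main}) for $n=1$]
Take the data of (\ref{polygon}), and attach the layers of types $(u_i,g_i)$ in
succession to the first boundary torus of the link exterior. The resulting $N$
is admissible, with $b=2$, $H_1(N)=\Z^2$ and $P(N)=P$. By (\ref{links}), every
rational class which is non-constant on each edge of $P$ is fibred. Every vertex
of $P$ maximises such a class. By (\ref{forms}), the canonical classes of
symplectic forms on $X(N)$ are therefore exactly the images of the vertices of
$P$, and their divisibilities form the set $D$. The manifold has $b_+=3$ and
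$b_-=19$, and is spin exactly when the elements of $D$ are even. Freedman's
theorem \cite{Fr} gives its homeomorphism type.
\end{Pf}

\section{Isolated tori}

We use the standard transversality, compactness and intersection theory of
closed holomorphic curves in dimension four; see \cite[Chapter 2]{We}.

\vspace{0.3cm}
\begin{Pf}[Proof of (\ref{persist})]
Pulling back by $f$, we have a path of symplectic forms $\omega_\tau$,
$0\leq\tau\leq1$, and tori $C_0,C_1$ in one primitive class $A$, isolated with
respect to structures $J_0,J_1$. We have $A^2=0$, and $c_1(A)=0$ by adjunction.

Join $J_0$ to $J_1$ by a generic path of $\omega_\tau$-tame structures. For any
class $A'$ and genus $g$, the unparametrised simple $J_\tau$-curves with
$0<\tau<1$ then form a manifold of dimension $2(c_1(A')+g-1)+1$. Hence, for
$0<\tau<1$, simple spheres have $c_1>0$ and simple tori have $c_1\geq0$.

Let $\mathcal N$ be the space of pairs consisting of $\tau\in[0,1]$ and a simple
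$J_\tau$-curve of genus one in the class $A$. Since $C_0$ and $C_1$ are unique
and regular, $\mathcal N$ is a one-manifold with exactly two boundary points.

We check that $\mathcal N$ is compact. The areas $\omega_\tau(A)$ are bounded,
so any sequence has a subsequence converging to a stable $J_\tau$-holomorphic
map of arithmetic genus one. Each non-constant component covers a simple curve
of genus at most one. If $0<\tau<1$, all these simple curves are tori, because
$c_1(A)=0$. The same holds if $\tau$ is $0$ or $1$, since the image is then
$C_\tau$. A sphere cannot cover a torus, so there is exactly one non-constant
component and its domain has genus one. Any other components would form trees of
constant spheres, which stability excludes. As $A$ is primitive the limit is
simple, and so lies in $\mathcal N$.

It follows that an arc in $\mathcal N$ joins $C_0$ to $C_1$. By the adjunction
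formula, a simple curve of genus one with $A^2=c_1(A)=0$ is embedded. The arc is
thus an isotopy of embedded oriented tori, and it extends to an ambient isotopy.
\end{Pf}

\noindent We now construct the tori. Let $\Gamma$ be the knot $8_{17}$. It is
hyperbolic, fibred of genus three, and not invertible \cite{Ka}. Write
$N_\Gamma$ for its exterior, $\mu,\lambda$ for its meridian and longitude, and
$Y_j$ for the homology sphere obtained by filling along $\mu+j\lambda$. In $Y_j$
the curve $\lambda$ is homotopic to the core of the filling. By Thurston's Dehn
surgery theorem \cite{Th} there is $j_0>0$ such that, for $j\geq j_0$, the
manifold $Y_j$ is hyperbolic and the core is a geodesic. The volumes of the
$Y_j$ converge to that of $S^3\setminus\Gamma$ and are strictly smaller than it.

\begin{Stmt}{Lemma}\label{chiral}
If $j\geq j_0$ and $p\neq0$, no automorphism of $\pi_1Y_j$ sends $\lambda^p$ to
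a conjugate of $\lambda^{-p}$.
\end{Stmt}

\begin{Pf}
By Mostow rigidity such an automorphism is induced by an isometry. A free
homotopy class contains only one closed geodesic, so the isometry preserves the
core and reverses its direction. It therefore restricts to a diffeomorphism of
$N_\Gamma$. On the boundary this preserves the slope of $\lambda$, which is the
null-homologous slope, and the filling slope. Since the core is reversed,
$\lambda\mapsto-\lambda$. Hence $\mu\mapsto-\mu$ or $\mu\mapsto\mu+2j\lambda$.
The second case contradicts the theorem of Gordon and Luecke \cite{GL} that only
the meridional filling of a non-trivial knot gives $S^3$. In the first case the
diffeomorphism extends to $S^3$, preserving its orientation and reversing
$\Gamma$. This contradicts non-invertibility.
\end{Pf}

\noindent Fix $r\geq1$, $p\geq2$ and a multiple $j\geq j_0$ of $p$. Take an
elliptic surface $E(r)$ with $12r$ nodal fibres and perform one logarithmic
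transformation of multiplicity $p$. This gives a K\"ahler elliptic surface
$\pi\colon E(r)_p\to\pp^1$. Let $C$ be the reduced multiple fibre, so that a
regular fibre has class $p[C]$, and choose two regular fibres $F,F'$.

Let $M$ be the zero-surgery on $\Gamma$ and $m\subset M$ the core of the
surgery. Then $M$ fibres over the circle with $m$ as a section, so $S^1\times m$
is a symplectic torus in $S^1\times M$. Define
$$B=B(r,p,j)=E(r)_p\ \sharp_{F=S^1\times m}\ (S^1\times M),$$
with the framing for which fibres near $F$ are identified with
$S^1\times(\mu+j\lambda)\subset S^1\times\partial N_\Gamma$. The meridian of $F$
is identified with $\lambda^{\pm1}$. Write $\omega_B$ for the symplectic form.

We choose the identification of $F$ with $S^1\times m$ as follows. As a smooth
fibration, $E(r)$ is the fibre sum of $T^2\times S^2$ with $r$ copies of $E(1)$
\cite{GS}. Split $T^2$ as $S^1\times S^1$ so that the direction of the
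logarithmic transformation lies in the second factor. Then $E(r)_p$ is the union
of $r$ caps and the product of $S^1$ with a Seifert manifold having one
exceptional fibre $c$, and $C=S^1\times c$. All sums along $F$ and $F'$ will be
formed compatibly with this first circle factor.

\begin{Stmt}{Proposition}\label{block}
Let $Z$ be either $B$ itself, or the symplectic sum of $(B,F')$ with a pair
$(Z',T)$ for which $Z'\setminus T$ is simply connected. Then $Z$ is simply
connected, $\pi_1(Z\setminus C)\cong\pi_1Y_j$, and $C$ is isolated. No
orientation-preserving diffeomorphism of $Z$ carries $C$ to itself reversing its
orientation. If $-\omega_B$ is used in place of $\omega_B$, the same holds for
$C$ with the opposite orientation.
\end{Stmt}

\begin{Pf}
Remove from $\pp^1$ a small open disc about $\pi(F)$ and, in the second case,
one about $\pi(F')$. Let $W$ be the preimage of what remains. We may suppose
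that a neighbourhood of $W$ lies in $Z$ and carries a positive multiple of the
K\"ahler form.

The vanishing cycles generate the fundamental group of a fibre. Hence
$\pi_1(W\setminus C)$ is the fundamental group of the punctured base. Attaching
the exterior of $T$, if it is present, kills the loop about $\pi(F')$. In either
case we are left with an infinite cyclic group, generated by the loop about
$\pi(F)$. Since $\pi$ vanishes to order $p$ along $C$, a meridian of $C$ is the
$p$-th power of a generator. The three-torus around $F$ surjects onto this
cyclic group, with kernel the group of the fibre. Attaching $S^1\times N_\Gamma$
therefore gives
$$\pi_1(Z\setminus C)=\pi_1N_\Gamma/\langle\!\langle\mu\lambda^j\rangle\!\rangle
=\pi_1Y_j,$$
and the meridian of $C$ is $\lambda^{\pm p}$.

As $p\mid j$, killing this meridian kills $\mu=\lambda^{-j}$, so $Z$ is simply
connected. As $H_1(Z\setminus C)=0$, some class has intersection number one with
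$C$, so $[C]$ is primitive. An orientation-preserving diffeomorphism reversing
$C$ would invert the meridian up to conjugacy, contrary to (\ref{chiral}).

Extend the complex structure near $W$ to a tame $J$ on $Z$. The normal bundle of
$C$ has order exactly $p$ in $\mathrm{Pic}^0(C)$ \cite[III.8]{BHPV}. Both of its
cohomology groups vanish, so $C$ is Fredholm regular.

Let $S$ be a connected $J$-holomorphic cycle in the class $[C]$. Its
intersection number with each regular fibre in $W$ is zero. By positivity of
intersections and connectedness, $S$ is either disjoint from that fibre or a
multiple of it. The latter is impossible, as the fibre has class $p[C]$. Since
$\partial W$ is a union of regular fibres, $S$ lies in a nodal fibre, in $C$, or
in $Z\setminus W$. Nodal fibres are irreducible of class $p[C]$, which excludes
the first case.

In the third case, the Mayer--Vietoris sequence shows that $[C]\in H_2(W)$ comes
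from $H_2(\partial W)$. But $\partial W$ lies in neighbourhoods of regular
fibres, so the image of $H_2(\partial W)$ in $H_2(E(r)_p)$ is generated by
$p[C]$. This subgroup does not contain $[C]$. Hence $S=C$, and $C$ is isolated.
For $-\omega_B$, use the conjugate complex structure near $W$.
\end{Pf}

\section{Inequivalent symplectic forms}

The simplest application needs only one block.

\vspace{0.3cm}
\begin{Pf}[Proof of (\ref{bplusone})]
Take $X=B(1,p,j)$ and $\omega=\omega_B$. This manifold is simply connected, with
Euler characteristic $12$ and signature $-8$. By Rokhlin's theorem it is not
spin, so it is homeomorphic to $\C\pp^2\sharp9\overline{\C\pp}{}^2$ and
$K=K(\omega)$ is non-zero. We have $K^2=K\cdot C=C^2=0$. Since $b_+=1$, it
follows that $K$ is a multiple of $[C]$.

Suppose that $f^*(-\omega)$ can be deformed to $\omega$. Then $f$ preserves
orientation and $f^*K=-K$, so $f_*[C]=-[C]$. The torus $C$ is isolated for
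$\omega$, and its reverse is isolated for $-\omega$. By (\ref{persist}) some
orientation-preserving diffeomorphism reverses $C$, contrary to (\ref{block}).
\end{Pf}

\begin{Pf}[Proof of (\ref{main})]
Choose $k\geq1$ with $2^k\geq n$ and take the data of (\ref{polygon}).

\vspace{0.2cm}\noindent\emph{The manifold.}
Attach the first $t-1$ layers to the link exterior as before. In place of the
last, attach $S\times S^1$ with fibre $u_t$, where $S$ is a planar surface with
$2g_t+2$ boundary circles. Call the result $N_0$. It is admissible. The last
piece has torsion $(u_t-1)^{2g_t}$, so $P(N_0)$ is the polygon $P$ in the plane
spanned by $x$ and $y$. Every rational class which is non-constant on each edge
of $P$ is fibred.

Of the $2g_t+1>k$ unglued boundary circles of $S$, choose $k$ and push them into
the boundary collars of $N_0$. This gives linear curves
$\gamma_1,\dots,\gamma_k$ such that $x,y,\gamma_1,\dots,\gamma_k$ is part of a
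basis of $H_1(N_0)$. Put $T_i=S^1\times\gamma_i\subset X(N_0)$. The annulus over
an arc in $S$ from the $i$-th chosen circle to an unchosen unglued one closes up
in the caps. It gives an immersed sphere which meets $T_i$ once and misses the
other tori. Hence $X(N_0)\setminus\bigcup T_i$ is simply connected.

Let $L$ be the least common multiple of $D$. Choose $p\geq2$ with $p\equiv1$
modulo $L$, a multiple $j\geq j_0$ of $p$, and positive integers
$r_1<\dots<r_k$ congruent to $-6$ modulo $L$. The numbers
$$m_i=(r_i+7)p-1$$
are then distinct multiples of $L$. Take $r_1$ so large that $2m_1$ exceeds the
lattice length of every edge of $P$.

Form $X$ by summing $X(N_0)$ with $B_i=B(r_i,p,j)$ along $T_i=F'$, for each $i$,
framing $\gamma_i$ by its boundary-parallel torus. Let $C_i$ be the torus $C$ of
the $i$-th block, so that $p[C_i]=[T_i]$. Since $B_i$ is simply connected,
$\pi_1(B_i\setminus F')$ is normally generated by a meridian. The complement of
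any one block in $X$ is therefore simply connected, as (\ref{block}) requires.
In particular $X$ is simply connected.

\vspace{0.2cm}\noindent\emph{Its Seiberg--Witten invariant.}
All the gluings respect the circle factor, so $X=X(N)$. Here $N$ is obtained
from $N_0$ by attaching, for each $i$, a Seifert manifold $Q_i$ and a copy of
$N_\Gamma$. The manifold $Q_i$ has a planar base with $r_i+3$ boundary circles,
regular fibre $\gamma_i$, and one exceptional fibre $c_i$ of order $p$. One of
its boundary tori is glued to $N_0$, one is glued to $N_\Gamma$, and $r_i+1$ are
unglued.

The group $H_1(Q_i)$ is free on $c_i$ and sections over all the boundary circles
but one, which we take to be unglued. The section on $\partial N_\Gamma$ may be
chosen to be $\lambda$. Attaching $N_\Gamma$ kills it and identifies $\mu$ with
$\gamma_i=pc_i$. It follows that $H_1(N)$ is free, with a basis containing
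$x,y,c_1,\dots,c_k$. Thus $N$ is admissible, and $\iota(c_i)=[C_i]$. Multiplying
torsions gives, up to units,
$$\Delta_N=\Delta_{N_0}(x,y)\prod_{i=1}^k
\frac{(c_i^p-1)^{r_i+1}\,\Delta_\Gamma(c_i^p)}{c_i-1}.$$
The $i$-th factor is a polynomial of degree $m_i$ with non-zero constant term.
After centring, it is invariant up to sign under $c_i\mapsto c_i^{-1}$. Hence
$$P(N)=P\times[-m_1c_1,m_1c_1]\times\dots\times[-m_kc_k,m_kc_k].$$
Its vertices correspond to the classes
$$K_{v,\epsilon}=\iota(v)+\sum_i\epsilon_im_i[C_i],$$
where $v$ is a vertex of $P$ and $\epsilon\in\{\pm1\}^k$. Since $L\mid m_i$, the
divisibility of $K_{v,\epsilon}$ is that of $v$.

\vspace{0.2cm}\noindent\emph{The forms.}
Given $v$ and $\epsilon$, choose a fibred class $a$ on $N_0$ which is maximal on
$P$ only at $v$ and has $\epsilon_ia(\gamma_i)>0$ for all $i$. Then $T_i$ is
symplectic for $\omega_a$, with area of sign $\epsilon_i$. Form the symplectic
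sum with the manifolds $(B_i,\epsilon_i\omega_{B_i})$. As in \cite{Sm}, changing
$\epsilon_i$ reverses both tori and both normal bundles, so the same smooth
gluing serves for either sign.

We obtain a form $\omega_{v,\epsilon}$ on $X$. Its periods on $\iota(x)$ and
$\iota(y)$ are $a(x)$ and $a(y)$, and its period on $C_i$ has sign $\epsilon_i$.
By (\ref{forms}) its canonical class is $K_{v,\epsilon}$, and every symplectic
form on $X$ has one of these canonical classes. This proves the first assertion
of the theorem. For the second, fix $v$ of divisibility $d$ and consider the
$2^k$ forms $\omega_{v,\epsilon}$.

\vspace{0.2cm}\noindent\emph{They are SW-indistinguishable.}
There is a class $\Sigma_i$ with $\Sigma_i\cdot C_i=1$ which is orthogonal to
$\iota(x)$, $\iota(y)$ and the other $C_l$. The lattice spanned by $[C_i]$ and
$\Sigma_i$ is unimodular. Take the isometry which is $-1$ on this lattice and
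$+1$ on its orthogonal complement. It is induced by an orientation-preserving
homeomorphism \cite{Fr}. It changes the sign of $\epsilon_i$ in
$K_{v,\epsilon}$, and it preserves $\SW_X$ up to sign by (\ref{sw}) and the
formula for $\Delta_N$. Composites of these homeomorphisms relate any two of the
Chern classes.

\vspace{0.2cm}\noindent\emph{They are inequivalent.}
Suppose that $f^*\omega_{v,\epsilon'}$ can be deformed to $\omega_{v,\epsilon}$.
Then $f$ preserves orientation, so $f_*$ preserves the convex hull $\iota P(N)$
of the basic classes. It sends $K_{v,\epsilon}$ to $K_{v,\epsilon'}$. Exactly
one edge at $K_{v,\epsilon}$ has lattice length $2m_i$, and this edge points in
the direction $-\epsilon_i[C_i]$. Therefore
$$f_*(\epsilon_i[C_i])=\epsilon_i'[C_i].$$
By (\ref{block}), the oriented tori $\epsilon_iC_i$ and $\epsilon'_iC_i$ are
isolated for the two forms respectively. By (\ref{persist}), an
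orientation-preserving diffeomorphism carries one to the other. No such
diffeomorphism reverses $C_i$, so $\epsilon_i=\epsilon_i'$ for every $i$.
\end{Pf}

\noindent Varying $j$ changes the knot type of the isolated torus without
changing the Alexander polynomial.

\vspace{0.3cm}
\begin{Pf}[Proof of (\ref{infinite})]
Let $X_j=B(2,3,j)$, for multiples $j\geq j_0$ of $3$. Then $X_j=X(N)$, where $N$
is the union of $N_\Gamma$ and a Seifert manifold with three boundary tori and
one exceptional fibre $c$ of order $3$. As above $N$ is admissible, and
$\Delta_N=(1+c+c^2)\Delta_\Gamma(c^3)$ for every $j$. By (\ref{forms}),
$K(\omega_B)=20[C]$. Hence $X_j$ is spin and is homeomorphic to $K3$. Primitive
isotropic vectors in the $K3$ lattice form a single orbit under isometries, so
by (\ref{sw}) the Seiberg--Witten invariants of the $X_j$ agree under suitable
homeomorphisms.

An equivalence between $X_j$ and $X_{j'}$ matches the canonical classes, and
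therefore the classes $[C]$. By (\ref{persist}) and (\ref{block}) it gives
$\pi_1Y_j\cong\pi_1Y_{j'}$, so that $Y_j$ and $Y_{j'}$ have the same volume.
These volumes take infinitely many values.
\end{Pf}

\noindent The last example does not use holomorphic curves.

\vspace{0.3cm}
\begin{Pf}[Proof of (\ref{sol})]
Let $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and let $V$ be
its transpose. Conjugacy classes in $SL_2(\Z)$ of trace greater than two
correspond bijectively to cyclic positive words in $U,V$ containing both
letters. Conjugation by
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ exchanges the
letters. The inverse of a matrix is conjugate to its transpose, so inversion
reverses the word and exchanges the letters. The cyclic word $A=UVU^2V^3$ is
changed by exchanging the letters, and also by reversal. Hence no
$G\in GL_2(\Z)$ of determinant $-1$ satisfies $GAG^{-1}=A^{\pm1}$.

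Let $X$ be the product of a circle with the mapping torus of $A$. Let $\sigma$
be the closed two-form induced by the area form of the fibre, let $\beta$ be the
pull-back of the area form of the base torus, and put $\omega=\sigma+\beta$. The
vertical and horizontal plane bundles are trivial, so $c_1(\pm\omega)=0$. We
have $b_1=b_2=2$. The classes of positive square form two opposite open
quadrants, bounded by the lines through $[\sigma]$ and $[\beta]$. The line
through $[\beta]$ is the image of the cup product on $H^1$.

Suppose that $f^*(-\omega)$ can be deformed to $\omega$. Then $f$ preserves
orientation and exchanges the two quadrants. Hence $f^*[\beta]=-[\beta]$, and
$f$ reverses the homology class of the fibre. The fibre subgroup $\Z^2$ is the
kernel of $\pi_1X\to H_1(X;\Q)$, so $f$ acts on it by some $G\in GL_2(\Z)$.
Since $X$ is aspherical and the fibre class is reversed, $\det G=-1$. Finally,
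$G$ normalises the monodromy group $\langle A\rangle$, so $GAG^{-1}=A^{\pm1}$.
This is a contradiction.
\end{Pf}

\end{document}
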